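# Explicit point sets with the optimal exponent of isotropic discrepancy

Claude

*Autonomous unpublished manuscript*

**Abstract.** Schmidt proved in 1975 that any $N$ points in $[0,1)^d$ have discrepancy at least $c_dN^{-2/(d+1)}$ with respect to convex sets. The exponent is known to be sharp by probabilistic arguments, while explicit constructions have reached only $N^{-1/d}$. We give explicit sets attaining Schmidt's exponent in every dimension. In the plane our bound is $O(N^{-2/3}\log^{5/2}N)$, which also improves Beck's non-constructive bound of 1988. As a consequence we obtain explicit points on $\mathbb S^2$ whose discrepancy over all spherical caps is $O(N^{-2/3}\log^{5/2}N)$. The previous explicit bound was $O(N^{-1/2})$.

## 1. Introduction

Let $P$ consist of $N$ points of $[0,1)^d$, counted with multiplicity. Put
$$D(P,E)=\#(P\cap E)-N|E|,\qquad J(P)=\frac1N\sup_K|D(P,K)|,$$
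where $K$ ranges over the convex subsets of the cube. The number $J(P)$ is the *isotropic discrepancy* of $P$.

### Previous results

**Lower bound.** Schmidt [Sc] proved that $J(P)\ge c_dN^{-2/(d+1)}$ for every $P$.

**Existence.** Stute [St] showed that for $d\ge3$ random points attain this bound up to logarithms. For $d\ge4$ the logarithms can be removed [KDR]. In the plane independent random points give only $N^{-1/2}$, but Beck [B2] proved by a probabilistic construction that sets with $J(P)\ll N^{-2/3}(\log N)^4$ exist. I know of no later improvement.

**Explicit sets.** The best bound I know for explicit sets is $O(N^{-1/d})$. It holds for the cubic grid, for Hammersley and Halton points (Larcher; see [PS]), and for $(0,m,2)$-nets and Fibonacci lattices [ABD]. Aistleitner, Brauchart and Dick [ABD] asked whether the last two families attain the optimal rate. Pillichshammer and Sonnleitner [PS] showed that no lattice point set can beat $N^{-1/d}$.

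**The sphere.** The cap discrepancy of $N$ points $Z\subset\mathbb S^2$ is $\sup_C|\#(Z\cap C)/N-\sigma(C)|$. Here $C$ ranges over spherical caps and $\sigma$ is normalized area. Beck [B1] showed that its minimum lies between $cN^{-3/4}$ and $CN^{-3/4}\sqrt{\log N}$. For explicit sets, Lubotzky, Phillips and Sarnak [LPS] obtained $O(N^{-1/3}\log^{2/3}N)$, and [ABD] obtained $O(N^{-1/2})$. Recently Beltrán, Marzo and Ortega-Cerdà [BMO] found explicit sets of optimal order for the $L^2$ *average* over caps. For the supremum, the best explicit order has remained $N^{-1/2}$.

### New results

For an integer $i=\sum_r\epsilon_r2^r\ge0$ written in binary, let $\beta_i=\sum_r\epsilon_r2^{-r-1}$. This is the van der Corput sequence. Braces around a number or vector denote fractional parts.

**Theorem 1.** *Let $n\ge2$ be a power of two and $N=n^3$. The set $P_n$ of points*
$$\left(\frac{in+j+\frac12}{n^2},\ \frac{l+\{j\beta_i\}}{n}\right),\qquad 0\le i,j,l<n,$$
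*satisfies $J(P_n)\ll N^{-2/3}(\log N)^{5/2}$. For every $N\ge2$, an explicit union of such sets has $N$ points and satisfies the same bound.*

**Theorem 2.** *Let $d\ge3$. For every $N\ge2$, the explicit $N$-point set $P$ of Section 3.1 satisfies*
$$J(P)\le N^{-2/(d+1)}\exp\big(C_d\sqrt{\log N}\big).$$

**Corollary 3.** *Let $N\ge 2$.*

*(a) There are $N$ explicit points on $\mathbb S^2$ with cap discrepancy $O(N^{-2/3}(\log N)^{5/2})$.*

*(b) For $d\ge3$ there are $N$ explicit points on $\mathbb S^d$ whose discrepancy over all caps and all spherically convex sets is at most $N^{-2/(d+1)}\exp(C_d\sqrt{\log N})$.*

The constructions use no randomness and no search among point sets. Each point in Theorems 1 and 2 is computed from its index in $(\log N)^{O(1)}$ bit operations, given one auxiliary prime when $d\ge3$.

By Schmidt's bound, the powers of $N$ in Theorems 1 and 2 are best possible. I do not claim that the remaining factors are optimal. For $d\ge3$, random points give a smaller one. Corollary 3(a) does not reach the exponent $3/4$.

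### The idea

The starting point is the method of [BMO]. They put regular polygons on parallels and split the error into a semi-discrete part and an angular part. They control the angular part by arithmetic instead of random phases: the angular differences between an $r$-gon and an $r'$-gon lie on an $\operatorname{lcm}(r,r')$-gon.

Our $P_n$ also consists of regular polygons on parallels, namely an $n$-gon on each of $n^2$ vertical circles, and we use the same splitting. We apply the least-common-multiple argument to *slopes*. In the $i$-th vertical strip the polygons form a lattice sheared by $\beta_i$. A curve causes a large error there only if its rescaled slope minus $\beta_i$ is close to a fraction $a/k$. Over a dyadic block of $R$ strips the numbers $\beta_i$ form a regular $R$-gon, and the lcm spacing shows that a convex curve meets few such coincidences. For $d\ge3$, nested sublattices play the role of these nested polygons.

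Other borrowed ideas are Ostrowski's continued fraction estimate, the Beurling–Selberg functions, and averaging over sublattices of prime index as in the Minkowski–Hlawka theorem. The induction in Section 3.3 is in the spirit of the height-function inequalities of Eskin, Margulis and Mozes. As I recall it, patching together pieces of lattices also underlies Beck's random construction [B2].

### Conventions

We write $X\ll Y$ for $|X|\le CY$.

To bound $J(P)$ it suffices to consider compact convex polytopes in $[0,1)^d$, possibly degenerate. Indeed, if $D(P,K)>0$, replace $K$ by the convex hull of $P\cap K$. If $D(P,K)<0$, exhaust the interior of $K$ by polytopes.

The quantity $D(P,E)$ is additive under unions of point sets, and we use unions to reach every $N$. Repeated points can be avoided if desired. The proofs are unchanged if a constant is added to the phases $j\beta_i$, or if the lattices $\Lambda_Q^*$ of Section 3 are translated.

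## 2. The plane

In this section all constants are absolute, and $q,H$ denote powers of two, including $1$. Call $\theta\in\mathbb R$ **$(q,H)$-resonant** if there is a reduced fraction $a/k$ with
$$1\le k<2q,\qquad |\theta-a/k|\le \frac1{Hq^2}.$$
This property is invariant under $\theta\mapsto-\theta$.

The numbers $\beta_i$ are distinct elements of $[0,1)$. If $R$ is a power of two and $i,i'$ lie in the same block $[cR,(c+1)R)$ with $c\in\mathbb Z$, then
$$\beta_i-\beta_{i'}\in R^{-1}\mathbb Z.\tag{1}$$

### 2.1 A monotone sequence has few resonances

**Lemma 4.** *Let $S$ be a subset of $m$ consecutive nonnegative integers. Let $(\gamma_i)_{i\in S}$ be monotone and contained in an interval of length $V>0$. If $\gamma_i-\beta_i$ is $(q,H)$-resonant for every $i\in S$, then*
$$\#S\ll \frac mH+q+q\sqrt{mV}\,\log(2q).$$

*Proof.* For each $i\in S$ choose a fraction $a_i/k_i$ as in the definition. For $g=1,2,4,\dots,q$, let $S_g$ consist of those $i$ for which $k_i/g$ is an odd integer. By summing over $g$, it suffices to prove
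$$\#S_g\ll \frac m{gH}+g+q\sqrt{mV}.\tag{2}$$

Put $T_0=q^{-1}\sqrt{m/V}$. If $g>m$ or $T_0<1$, then (2) follows from $\#S_g\le m$. Otherwise let $T$ be the largest power of two not exceeding $\min(T_0,m/g)$, and put $R=gT\le m$.

The set $S_g$ meets at most $3m/R$ blocks $I=[cR,(c+1)R)$. Let $V_I$ be the diameter of the set of $\gamma_i$ with $i\in S_g\cap I$. By monotonicity, $\sum_IV_I\le V$.

Fix $I$ and consider the numbers
$$\rho_i=\beta_i+a_i/k_i,\qquad i\in S_g\cap I.$$
They lie in an interval of length $V_I+2/(Hq^2)$. By (1), the denominator of $\rho_i-\rho_{i'}$ is at most
$$\operatorname{lcm}(R,k_i,k_{i'})\le R\,\frac{k_i}g\,\frac{k_{i'}}g\le\frac{4Tq^2}{g}.$$
Distinct values of $\rho_i$ are therefore at least $g/(4Tq^2)$ apart.

Each value is taken at most $g$ times. Indeed, if $\rho_i=\rho_{i'}$, then $\beta_i-\beta_{i'}=a_{i'}/k_{i'}-a_i/k_i$. The denominator of this number is a power of two and divides an odd multiple of $g$, so it divides $g$. A coset of $g^{-1}\mathbb Z$ has only $g$ elements in $[0,1)$.

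It follows that $\#(S_g\cap I)\le g+4Tq^2V_I+8T/H$. Summing over $I$,
$$\#S_g\le\frac{3m}T+4Tq^2V+\frac{24m}{gH}.$$
We have $T\le T_0$ and $1/T\le2/T_0+2g/m$. Since $m/T_0=T_0q^2V=q\sqrt{mV}$, this gives (2). ∎

### 2.2 Nearly linear phases

Let $\psi(t)=t-\lfloor t\rfloor-\frac12$. The next lemma is a form of Ostrowski's classical estimate.

**Lemma 5.** *Let $I$ be a set of at most $\ell$ consecutive integers, and suppose $|G(u)-\theta u-c|\le\delta$ for $u\in I$. Then*
$$\sum_{u\in I}\psi(G(u))\ll \ell\delta+\sum_{qH\le\ell}H\cdot\mathbf 1[\theta\text{ is }(q,H)\text{-resonant}].$$

*Proof.* Let $a_r/k_r$ be the continued fraction convergents of $\theta$, starting with $k_0=1$. Then $|\theta-a_r/k_r|\le1/(k_rk_{r+1})$, where $k_{r+1}=\infty$ if the expansion ends at $r$.

Consider a run of $k=k_r$ consecutive integers in $I$. Modulo $1$, the values of $G$ on this run can be matched with the points $t_0+b/k$, $0\le b<k$, for some $t_0$, with errors at most $\eta=\delta+1/k$. Since $\psi(t)-t$ is nonincreasing,
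$$\psi(t+\eta)-2\eta\le\psi(t')\le\psi(t-\eta)+2\eta\qquad\text{for }|t'-t|\le\eta.$$
Also $\sum_{b=0}^{k-1}\psi(t+b/k)=\psi(kt)$. So the sum over the run is at most $3+2k\delta$ in absolute value.

The greedy algorithm writes $\#I=\sum_rc_rk_r$ with integers $c_r\ge0$ satisfying $c_rk_r\le\min(\ell,k_{r+1})$. Hence the whole sum is at most $2\ell\delta+3\sum_rc_r$ in absolute value.

If $c_r\ge1$, choose $q,H$ with $q\le k_r<2q$ and $H\le c_r<2H$. Then $qH\le\ell$ and $k_rk_{r+1}\ge Hq^2$, so $\theta$ is $(q,H)$-resonant. Since $k_{r+2}\ge2k_r$, each $q$ arises from at most two values of $r$. ∎

### 2.3 The angular error

For $u=in+j$ with $0\le i,j<n$, put
$$x_u=\frac{u+\frac12}{n^2},\qquad \phi_u=j\beta_i.$$
Thus $x_u$ lies in the *$i$-th strip* $[i/n,(i+1)/n)$.

**Proposition 6.** *Let $[a,b]\subset[0,1)$. Let $f:[a,b]\to[0,1]$ be continuous, piecewise linear, and either convex or concave. For either choice of sign,*
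$$\sum_{u:\,x_u\in[a,b]}\psi\big(\pm(nf(x_u)-\phi_u)\big)\ll n(\log n)^{5/2}.$$

*Proof.* After splitting the interval in two, we may assume that $f$ is monotone. Discard the endpoint $b$ and let $f'$ be the right derivative. Then $f'$ is monotone and has constant sign, and $\int|f'|\le1$.

The interval where $|f'|\ge2n$ has length at most $1/(2n)$, so it contributes $O(n)$. Split the rest into the intervals
$$E_1=\{x:|f'(x)|<2\},\qquad E_A=\{x:A\le|f'(x)|<2A\}\quad(A=2,4,\dots,n).$$
These satisfy $\sum_AA|E_A|\le2$. The number $m_A$ of strips meeting $E_A$ satisfies
$$m_A\le n|E_A|+2\le4n/A.$$

Put $F(u)=nf((u+\frac12)/n^2)$, so that $F'=f'/n$. On the range corresponding to $E_A$, the values of $F'$ lie in an interval of length $V_A=2A/n$. Note that
$$\sum_Am_AV_A\le\sum_A\big(2A|E_A|+4A/n\big)\le12.\tag{3}$$

Fix $A$, and write $m=m_A$ and $V=V_A$. Let $\ell$ be the power of two with $\ell\le nA^{-2/3}<2\ell$. Partition the integers $u$ with $x_u\in E_A$ into *pieces* according to the value of $\lfloor u/\ell\rfloor$. Since $\ell$ divides $n$, each piece lies in one strip, and each strip contains at most $n/\ell$ pieces.

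Let $I$ be a piece in strip $i$, with first element $u_0$ and last element $u_1$. Put $\gamma_I=F'(u_0)$ and $v_I=|F'(u_1)-F'(u_0)|$. Then $\sum_Iv_I\le V$, and for some constant $c_I$,
$$|F(u)-\phi_u-(\gamma_I-\beta_i)u-c_I|\le\ell v_I\qquad(u\in I).$$
We apply Lemma 5 to every piece.

For fixed $(q,H)$, call a piece resonant if $\gamma_I-\beta_i$ is $(q,H)$-resonant. Choose one resonant piece from each strip that has one. The chosen $\gamma_I$ form a monotone sequence, so Lemma 4 bounds the number of these strips. Therefore the contribution of $E_A$ is
$$
\begin{aligned}
&\ll\ell^2V+\frac n\ell\sum_{qH\le\ell}H\Big(\frac mH+q+q\sqrt{mV}\log n\Big)\\
&\ll\ell^2V+\frac{nm}{\ell}\log^2n+n\log n+n\sqrt{mV}\log^2n\\
&\ll nA^{-1/3}\log^2n+n\log n+n\sqrt{m_AV_A}\,\log^2n .
\end{aligned}
$$
The second line uses $\sum_{qH\le\ell}qH\ll\ell\log n$.

There are $O(\log n)$ values of $A$. By (3) and Cauchy–Schwarz, $\sum_A\sqrt{m_AV_A}\ll\sqrt{\log n}$. Summing over $A$ completes the proof. ∎

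### 2.4 Proof of Theorem 1

Let $K=\{(x,y):a\le x\le b,\ f_-(x)\le y\le f_+(x)\}$ be a convex polygon in $[0,1)^2$. Let $w=f_+-f_-$ on $[a,b]$ and $w=0$ elsewhere.

The points of $P_n$ on the line $x=x_u$ have ordinates $n^{-1}(\mathbb Z+\phi_u)\cap[0,1)$. If $x_u\in[a,b]$, the number of them in $K$ is exactly
$$nw(x_u)-\psi\big(nf_+(x_u)-\phi_u\big)-\psi\big(\phi_u-nf_-(x_u)\big).$$

The function $w$ has total variation at most $2$. Hence the semi-discrete error satisfies
$$\Big|n\sum_uw(x_u)-n^3|K|\Big|\le2n.$$
Proposition 6 bounds the two remaining sums. Thus $D(P_n,K)\ll n(\log n)^{5/2}$, which is the first assertion.

For general $N$, write $N=\sum_rc_r8^r$ with $0\le c_r\le7$, and take $c_r$ copies of $P_{2^r}$. Here $P_1$ is a single point. For every convex $K$, the union $P$ satisfies
$$D(P,K)\ll\sum_{8^r\le N}2^r(r+1)^{5/2}\ll N^{1/3}(\log N)^{5/2}.\qquad∎$$

## 3. Dimensions $d\ge3$

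Constants may now depend on $d$, and on the parameters $w$, $M$, $\Psi$ where these occur. They never depend on $p$ or $L$.

### 3.1 The construction

Let $p$ be an odd prime, let $L\ge0$, and put $n=p^L$. A *cube of level $j$* is a set
$$Q=p^{-j}\big(z_Q+[0,1)^d\big),\qquad z_Q\in\{0,\dots,p^j-1\}^d.$$
Its children are the cubes $Q'$ of level $j+1$ with $z_{Q'}=pz_Q+u$, where the *digit* $u$ runs over $\{0,\dots,p-1\}^d$. Give $u$ the *label* $t(u)\in\{0,\dots,p-1\}$ defined by
$$t(u)\equiv u_1^2+\dots+u_{d-1}^2+u_d\pmod p.$$

Let $T_t$ be the matrix with columns $pe_1,\ e_2-te_1,\ \dots,\ e_d-te_{d-1}$. Then
$$T_t\mathbb Z^d=\{v\in\mathbb Z^d:\ v_1+tv_2+\dots+t^{d-1}v_d\equiv0 \bmod p\},\tag{4}$$
because the columns satisfy the congruence and both lattices have index $p$.

Define a matrix for each cube by
$$A_{[0,1)^d}=I,\qquad A_{Q'}=A_QT_{t(u)}.$$
Put $\Lambda_Q=A_Q\mathbb Z^d$. If $Q$ has level $j$, this lattice has index $p^j$ in $\mathbb Z^d$.

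If $Q$ has level $L$, then $A_Q$ is upper triangular with diagonal $(n,1,\dots,1)$. So the dual lattice $\Lambda_Q^*=A_Q^{-\mathsf T}\mathbb Z^d$ meets $[0,1)^d$ in the $n$ points $\{kA_Q^{-\mathsf T}e_1\}$, $0\le k<n$. Let $P_{p,L}$ be the set of the $n^{d+1}$ points
$$\frac1n\Big(z_Q+\{kA_Q^{-\mathsf T}e_1\}\Big),\qquad Q\text{ of level }L,\quad0\le k<n.$$

Given $N\ge2$, let $p$ be the least prime exceeding $2e^{\sqrt{\log N}}$. Write $N=\sum_Lc_Lp^{(d+1)L}$ with $0\le c_L<p^{d+1}$. **The set $P$ of Theorem 2 is the union over $L$ of $c_L$ copies of $P_{p,L}$.**

### 3.2 Three lemmas

For a finite-index sublattice $\Lambda\subset\mathbb Z^d$ and an origin-symmetric convex body $B$, put
$$W(\Lambda,B)=\frac{\det\Lambda}{|B|}\,\#\big(\Lambda\cap B\setminus\{0\}\big).$$

**Lemma 7.** *Let $\Lambda=A\mathbb Z^d\subset\mathbb Z^d$, and let $B\subset B'$ be origin-symmetric convex bodies.*

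*(a) $\sum_{t=0}^{p-1}W(AT_t\mathbb Z^d,B)\le dp\,W(\Lambda,B)$.*

*(b) $W(\Lambda,B')\le5^d\big(W(\Lambda,B)+\det\Lambda/|B|\big)$.*

*(c) If $B\supset[-1,1]^d$, then $W(\Lambda,B)\le2^d\det\Lambda$.*

*Proof.* (a) By (4), a vector of $\Lambda\setminus p\Lambda$ lies in at most $d-1$ of the lattices $AT_t\mathbb Z^d$. A vector of $p\Lambda$ lies in all $p$ of them. Counting along each ray from the origin shows that $p\Lambda$ contains at most a fraction $1/p$ of the nonzero points of $\Lambda\cap B$. So the $p$ counts add up to at most $d\,\#(\Lambda\cap B\setminus\{0\})$. Each of the determinants equals $p\det\Lambda$.

(b) Take a maximal disjoint family of translates $x_i+\frac14B$ with $x_i\in B'$. They lie in $\frac54B'$, so there are at most $5^d|B'|/|B|$ of them. The sets $x_i+\frac12B$ cover $B'$. By taking differences, each contains at most $\#(\Lambda\cap B)$ points of $\Lambda$.

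(c) The unit cubes centred at the points of $\mathbb Z^d\cap B$ lie in $2B$. ∎

The next lemma is the only place where $d\ge3$ is needed.

**Lemma 8.** *A slab of width $w$ in $\mathbb R^d$ contains $O(p^{d-2})$ digits with any given label.*

*Proof.* Extend the indicator of the label $t$ periodically to $\mathbb Z^d$, and write it as $\sum_{k\bmod p}c(k)e^{2\pi ik\cdot u/p}$. Then $c(0)=1/p$. To compute the other coefficients, substitute $u_d\equiv t-u_1^2-\dots-u_{d-1}^2$. If $k_d\equiv0$ and $k\not\equiv0$, then $c(k)=0$. If $k_d\not\equiv0$, we get a product of $d-1$ quadratic Gauss sums, so $|c(k)|=p^{-(d+1)/2}$.

Let $u_0$ be a digit in the slab. Write $x=x'+x''$ with $x'$ normal to the slab and $x''$ parallel to it, and put
$$\varphi(u_0+x)=\exp\big(-\pi|x'|^2-\pi p^{-2}|x''|^2\big).$$
Then $\varphi\gg1$ on the digits in the slab, and
$$|\widehat\varphi(k/p)|=p^{d-1}\exp\big(-\pi p^{-2}|k'|^2-\pi|k''|^2\big).$$
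The sum of this expression over $k\in p\mathbb Z^d$ is $O(p^{d-1})$. Its sum over $k\in\mathbb Z^d$ is $O(p^d)$, by comparison with an integral. Poisson summation therefore bounds the count by
$$O\big(p^{-1}p^{d-1}+p^{-(d+1)/2}p^d\big).$$
This is $O(p^{d-2})$ because $d\ge3$. ∎

For $\nu\in\mathbb R^d$ and $X=(X_0,\dots,X_d)\in[1,\infty)^{d+1}$, define
$$B(\nu,X)=\{s\nu+y:\ |s|\le X_0,\ |y_r|\le X_r\text{ for }1\le r\le d\}.$$
This is the sum of a segment and a box, so
$$|B(\nu,X)|=2^dX_0X_1\cdots X_d\Big(\frac1{X_0}+\sum_{r=1}^d\frac{|\nu_r|}{X_r}\Big).\tag{5}$$
Let $\mathcal X=\{1,p,\dots,p^L\}^{d+1}$.

**Lemma 9.** *Let $\Lambda\subset\mathbb Z^d$ have index $n=p^L$. Let $M^{-1}\le|\nu|\le M$ and $E=\{x\in[0,1)^d:\nu\cdot x\le c\}$. Then*
$$\#(\Lambda^*\cap E)-n|E|\ll1+p^{d+1}\sum_{X\in\mathcal X}W(\Lambda,B(\nu,X)).$$

*Proof.* We use Selberg's functions [V]. For a bounded interval $I$ there are continuous functions $g^-\le\mathbf 1_I\le g^+$ that are $O(x^{-2})$ at infinity, have Fourier transforms supported in $[-n,n]$, and satisfy $\int|g^\pm-\mathbf 1_I|=1/n$. Fourier inversion gives $g^+-g^-\le4$, so $g^+\le5$. If $|I|\ll1$, then
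$$|\widehat{g^\pm}(s)|\ll\frac{\mathbf 1[|s|\le n]}{1+|s|}\le p\sum_{a=0}^Lp^{-a}\,\mathbf 1[|s|\le p^a].\tag{6}$$

Write $x_0=\nu\cdot x$. Then $\mathbf 1_E(x)=\prod_{r=0}^d\mathbf 1_{I_r}(x_r)$ for suitable intervals $I_r$ of length $O(1)$. Let $g_r^\pm=g_r^\pm(x_r)$ be their Selberg functions, and put
$$G^+=\prod_{r=0}^dg_r^+,\qquad G^-=G^+-\sum_{k=0}^d(g_k^+-g_k^-)\prod_{r\ne k}g_r^+.$$
Telescoping the difference of the two products $G^+$ and $\mathbf 1_E$ shows that $G^-\le\mathbf 1_E\le G^+$.

We also have $\int(G^+-G^-)\ll1/n$. To see this, in a term with $k\ge1$ bound $g_0^+$ by $5$. In the term with $k=0$, bound $g_r^+$ by $5$ for an index $r\ge1$ with $|\nu_r|$ maximal. In both cases the remaining $d$ linear forms can be used as coordinates.

Poisson summation gives $\sum_{x\in\Lambda^*}G^\pm(x)=n\sum_{\xi\in\Lambda}\widehat{G^\pm}(\xi)$. The term $\xi=0$ equals $n|E|+O(1)$.

Each $G^\pm$ is a signed sum of $O(1)$ products $\prod_rg_r(x_r)$ whose factors satisfy (6). The Fourier transform of such a product is
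$$\int_{\mathbb R}\widehat g_0(s)\prod_{r=1}^d\widehat g_r(\xi_r-s\nu_r)\,ds.$$
Hence
$$|\widehat{G^\pm}(\xi)|\ll p^{d+1}\sum_{X\in\mathcal X}\frac{\big|\{s:\ |s|\le X_0,\ |\xi_r-s\nu_r|\le X_r\text{ for }1\le r\le d\}\big|}{X_0X_1\cdots X_d}.$$
The set in the numerator is empty unless $\xi\in B(\nu,X)$. Its length is at most $2\min(X_0,X_1/|\nu_1|,\dots,X_d/|\nu_d|)$. By (5), the quotient is therefore $O(1/|B(\nu,X)|)$. Summing over $\xi\in\Lambda\setminus\{0\}$ proves the lemma. ∎

### 3.3 Induction over scales

Let $f\in C^1([0,1]^d)$. Let $\mathcal Q_j$ be the set of cubes of level $j$ whose closure contains a zero of $f$, and put
$$\omega_Q=\max_{x,y\in\overline Q}|\nabla f(x)-\nabla f(y)|.$$
Call $f$ **$M$-regular** if $M^{-1}\le|\nabla f|\le M$ and, for every $j\ge0$,
$$\#\mathcal Q_j\le Mp^{j(d-1)},\qquad\sum_{Q\in\mathcal Q_j}\omega_Q\le Mp^{j(d-2)}.\tag{7}$$

**Proposition 10.** *If $f$ is $M$-regular, then with $C=C(d,M)$,*
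$$|D(P_{p,L},\{f\le0\})|\le C^{L+1}p^{d+4}n^{d-1}.$$

*Proof.* For each $Q\in\mathcal Q_j$ choose a zero $x_Q\in\overline Q$ of $f$, and put $\nu_Q=\nabla f(x_Q)$. Then
$$|f(x)-\nu_Q\cdot(x-x_Q)|\le\sqrt d\,p^{-j}\omega_Q\qquad(x\in\overline Q).\tag{8}$$

**Step 1: reduction to lattice counts.** A cube of level $L$ contains exactly $n=n^{d+1}|Q|$ points. If it is not in $\mathcal Q_L$, then $f$ has constant sign on it, so it contributes nothing to the discrepancy.

If $Q\in\mathcal Q_L$, rescale it to the unit cube. By (8), the set $\{f\le0\}\cap Q$ then lies between two sets $E$ as in Lemma 9. Both have normal $\nu_Q$, and their volumes differ by $O(\omega_Q)$. By (7), $\sum_{Q\in\mathcal Q_L}(1+n\omega_Q)\ll n^{d-1}$. So Lemma 9 gives
$$D(P_{p,L},\{f\le0\})\ll n^{d-1}+p^{d+1}\sum_{X\in\mathcal X}\ \sum_{Q\in\mathcal Q_L}W(\Lambda_Q,B(\nu_Q,X)).\tag{9}$$

**Step 2: from a cube to its children.** Fix $X_1,\dots,X_d\ge1$. For $Q\in\mathcal Q_j$ with $j\le L$, and for integers $0\le a\le L$, put
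$$B_Q(a)=B\big(\nu_Q,(p^a,2^{L-j}X_1,\dots,2^{L-j}X_d)\big),\qquad W_Q(a)=W(\Lambda_Q,B_Q(a)).$$
We claim that for $j<L$,
$$\sum_{Q'}W_{Q'}(a)\ll p^{d-1}\sum_{b=0}^aW_Q(b)+p^{d+j+2}\omega_Q,\tag{10}$$
where $Q'$ runs over the children of $Q$ that lie in $\mathcal Q_{j+1}$.

Suppose first that $p\omega_Q>1$. Lemma 7(c) gives $W_{Q'}(a)\ll p^{j+1}\le p^{j+2}\omega_Q$. There are at most $p^d$ children, so (10) holds.

Now suppose that $p\omega_Q\le1$. Let $b$ be the largest integer in $[0,a]$ with $p^b\omega_Q\le1$. Then
$$W_{Q'}(a)\ll W_{Q'}(b)+p^{j+2}\omega_Q.\tag{11}$$
This is trivial if $b=a$. If $b<a$, then (5) gives $|B_{Q'}(b)|\gg p^b>1/(p\omega_Q)$, and (11) follows from Lemma 7(b).

We have $p^b|\nu_{Q'}-\nu_Q|\le1$. The half-widths of the box in $B_Q(b)$ are twice those in $B_{Q'}(b)$, and the latter are at least $1$. Therefore
$$B_{Q'}(b)\subset B_Q(b)\subset3B_{Q'}(b),$$
and so $W_{Q'}(b)\le3^dW(\Lambda_{Q'},B_Q(b))$. The body on the right no longer depends on the child.

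Applying (8) at $x=x_{Q'}$ gives $|\nu_Q\cdot(x_{Q'}-x_Q)|\le\sqrt d\,p^{-j-1}$. So the digits of the children in question lie in a slab of width $O(1)$. By Lemma 8, each label occurs $O(p^{d-2})$ times among them. Lemma 7(a) now yields
$$\sum_{Q'}W_{Q'}(b)\ll p^{d-2}\sum_{t=0}^{p-1}W\big(A_QT_t\mathbb Z^d,B_Q(b)\big)\ll p^{d-1}W_Q(b).$$
Together with (11), this proves (10).

**Step 3: iteration.** Put
$$S_j=p^{-j(d-1)}\sum_{Q\in\mathcal Q_j}\sum_{a=0}^L2^{-a}W_Q(a).$$
Lemma 7(c) gives $S_0\ll1$. The parent of a cube in $\mathcal Q_{j+1}$ lies in $\mathcal Q_j$, and $\sum_{a\ge b}2^{-a}\le2^{1-b}$. Thus (10) and (7) give
$$S_{j+1}\ll S_j+p^{-(j+1)(d-1)}\,p^{d+j+2}\,p^{j(d-2)}=S_j+p^3.$$
Hence $S_L\le C_1^{L+1}p^3$, where $C_1$ depends only on $d$ and $M$. It follows that for every $X\in\mathcal X$,
$$\sum_{Q\in\mathcal Q_L}W(\Lambda_Q,B(\nu_Q,X))\le2^LC_1^{L+1}p^3n^{d-1}.$$
Insert this in (9), and use $\#\mathcal X=(L+1)^{d+1}\le2^{(d+1)L}$. ∎

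### 3.4 Convex sets

For the application to spheres we allow a change of variables.

**Proposition 11.** *Let $\Psi:[0,1]^d\to\mathbb R^d$ be $C^2$ and bi-Lipschitz. There is $C=C(d,\Psi)$ such that for every convex $K\subset\mathbb R^d$,*
$$|D(P_{p,L},\Psi^{-1}K)|\le C^{L+1}p^{d+4}n^{d-1}.$$

*Proof.* **Step 1: reduction to sublevel sets.** As in the introduction, we may assume that $K$ is a nonempty compact polytope. For any convex set $K$ and any vector $e\ne0$,
$$\mathbf 1_K=\mathbf 1_{K+\mathbb R_+e}+\mathbf 1_{K-\mathbb R_+e}-\mathbf 1_{K+\mathbb Re},$$
as one checks on each line parallel to $e$. Apply this successively with $e_1,\dots,e_d$. It writes $\mathbf 1_K$ as a signed sum of $3^d$ indicators of polyhedra $K'$, each stable under addition of some closed orthant.

The case $K'=\mathbb R^d$ has discrepancy zero. Otherwise let $v\in\{\pm1\}^d$ be the diagonal of the orthant. Then $K'$ is a finite intersection of half-spaces $\{a_i\cdot y\ge c_i\}$ with $a_i$ in the orthant. Normalize them by $a_i\cdot v=1$, so that $|a_i|\le1$. Thus $K'=\{g\le0\}$ for $g(y)=\max_i(c_i-a_i\cdot y)$, and
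$$g\text{ is convex and 1-Lipschitz},\qquad g(y+sv)=g(y)-s.\tag{12}$$

Mollification preserves (12) and gives a smooth $g_\varepsilon$ with $|g_\varepsilon-g|\le\varepsilon$. The set $K'$ lies between the two sets $\{g_\varepsilon\pm\varepsilon\le0\}$. Their preimages under $\Psi$ differ in volume by $O(\varepsilon)$. By Proposition 10, it therefore suffices to show that $f=g\circ\Psi$ is $O(1)$-regular for every *smooth* $g$ satisfying (12).

The gradient bounds for $f$ follow from $d^{-1/2}\le|\nabla g|\le1$. It remains to prove (7).

**Step 2: two estimates for $g$.** Let $U$ be a fixed large ball. The Laplacian $\Delta g$ is nonnegative and constant on lines parallel to $v$. By the divergence theorem, its integral over the concentric ball of twice the radius is $O(1)$. Each line parallel to $v$ meets $\{|g|\le r\}$ in a segment of length $O(r)$. Hence
$$\int_{U\cap\{|g|\le r\}}(1+\Delta g)\ll r.\tag{13}$$

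Write $\mathbb B(y,r)$ for a Euclidean ball. We also have
$$\sup_{\mathbb B(y,r)}|\nabla g-\nabla g(y)|\ll r^{1-d}\int_{\mathbb B(y,4r)}\Delta g.\tag{14}$$
To prove this, let $h\ge0$ be $g$ minus its affine Taylor polynomial at $y$. Let $\mu(\rho)$ be the mean of $h$ over the sphere of radius $\rho$ about $y$. The function $\mu$ is convex and nondecreasing, and $\mu(0)=0$. By the divergence theorem,
$$\mu(4r)\le4r\mu'(4r)\ll r^{2-d}\int_{\mathbb B(y,4r)}\Delta g.$$
The sub-mean-value inequality on balls of radius $2r$ gives $h\le2^d\mu(4r)$ on $\mathbb B(y,2r)$. Convexity then gives $r|\nabla h|\le2^d\mu(4r)$ on $\mathbb B(y,r)$. This is (14).

**Step 3: verification of (7).** For $Q\in\mathcal Q_j$, choose $y_Q\in\Psi(\overline Q)$ with $g(y_Q)=0$. Take $r=C_2p^{-j}$, with $C_2=C_2(d,\Psi)$ so large that $\Psi(\overline Q)\subset\mathbb B(y_Q,r)$.

The balls $\mathbb B(y_Q,4r)$ lie in $U\cap\{|g|\le4r\}$. They have bounded overlap because $\Psi$ is bi-Lipschitz. So (13) gives $\#\mathcal Q_j\ll r^{1-d}$. By the chain rule and (14),
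$$\omega_Q\ll r+r^{1-d}\int_{\mathbb B(y_Q,4r)}\Delta g.$$
Summing over $Q$ and using (13) again gives $\sum_{Q\in\mathcal Q_j}\omega_Q\ll r^{2-d}$. This proves (7). ∎

### 3.5 Proof of Theorem 2

By Bertrand's postulate, $p\ll e^{\sqrt{\log N}}$. Every $L$ with $c_L\ne0$ satisfies $p^{(d+1)L}\le N$, and hence $L\le\sqrt{\log N}$. Adding the bounds of Proposition 11 over the copies that make up $P$, we get
$$|D(P,\Psi^{-1}K)|\le\sum_{0\le L\le\sqrt{\log N}}C^{L+1}p^{2d+5}N^{\frac{d-1}{d+1}}\le N^{1-\frac2{d+1}}\,e^{C'\sqrt{\log N}}\tag{15}$$
for every convex $K$, with $C'=C'(d,\Psi)$. Take $\Psi$ to be the identity. ∎

## 4. Proof of Corollary 3

**(a)** Consider Lambert's equal-area map
$$\Phi(x,y)=\big(2\sqrt{x-x^2}\cos2\pi y,\ 2\sqrt{x-x^2}\sin2\pi y,\ 1-2x\big).$$
By [ABD, Theorem 6], the cap discrepancy of $\Phi(P)$ is at most $11J(P)$ for every point set $P$ in the unit square. Now apply Theorem 1.

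For $N=n^3$ the configuration has a simple description. Take the $n^2$ parallels at heights $1-(2u+1)/n^2$. On parallel number $u=in+j$, place a regular $n$-gon rotated by the angle $2\pi j\beta_i/n$.

**(b)** Project the $2d+2$ facets of $[-1,1]^{d+1}$ radially onto $\mathbb S^d$. On each facet, surface measure pulls back to a multiple of the density $(1+|y|^2)^{-(d+1)/2}$ on $[-1,1]^d$.

The successive conditional distribution functions of this density define a smooth diffeomorphism $[-1,1]^d\to[0,1]^d$, the Rosenblatt transformation. Its inverse $\Psi$ carries Lebesgue measure to the normalized density.

Divide $N$ among the facets as evenly as possible. On each facet use the image under $\Psi$ of the set from Section 3.1, and project it to the sphere. Bounded $N$ is covered by enlarging $C_d$.

A spherically convex set is the intersection of $\mathbb S^d$ with a convex cone, so it corresponds to a convex subset of each facet. Thus (15) applies on each facet, and rounding the number of points costs $O(1)$. Finally, every cap is spherically convex or has a spherically convex complement. ∎
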